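\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sT}{\mathsf T}
\newcommand{\sS}{\mathsf S}
\newcommand{\sK}{\mathsf K}
\newcommand{\sP}{\mathsf P}
\newcommand{\sa}{\mathsf a}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
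\allowdisplaybreaks

\begin{document}
\title{Glauber Dynamics Is Bayes-Optimal\\ When It Does Not Know the Signal Strength}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Does Glauber dynamics on a Bayesian posterior reach the Bayes-optimal error in polynomial time? We show that it does for the spiked Wigner model with a Boolean spike, at every signal-to-noise ratio $\lambda>1$, when $\lambda$ is treated as an unknown with a prior of its own. The chain has no annealing schedule and needs no warm start. Our results are as follows.
\begin{enumerate}
\item From \emph{every} initialization, $\omega(N^2)$ steps give the correlation of a posterior sample, and the time average of the trajectory attains the minimum mean-squared error.
\item For the posterior that is told $\lambda$, the same statement is false once $\lambda$ is large.
\item At every temperature, Approximate Message Passing (AMP) started from the current state of Glauber dynamics converges to an approximate fixed point. Estimating $\lambda$ removes all spurious fixed points.
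\end{enumerate}
\end{abstract}

\tableofcontents

\section{Introduction}

Gibbs sampling is the default way to compute with a posterior distribution. In high-dimensional inference it often mixes exponentially slowly, and yet simulations going back to \cite{DKMZ11} find that its output is as accurate as that of the best message passing algorithms. Rajaraman and Wu \cite{RW25} asked for a proof of this phenomenon.

\begin{question}[\cite{RW25}]\label{q:main}
For a natural inference problem, does polynomial-time Glauber dynamics on the posterior match AMP and achieve the Bayes-optimal error?
\end{question}

Their test case, and ours, is the spiked Wigner model. One observes
\[ M=W+\frac{\lambda}{N}xx^\top , \]
where $x$ is uniform on $\{\pm1\}^N$ and $W$ is an independent GOE matrix, with variance $1/N$ off the diagonal and $2/N$ on it. Nontrivial estimation is possible exactly when $\lambda>1$. Write $\mu_{J,v}(\sigma)\propto\exp(\frac12\sigma^\top J\sigma+v^\top\sigma)$ for an Ising model and $\mu_J=\mu_{J,0}$. If $\lambda$ is known, the posterior is $\mu_{\lambda M}$.

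The paper \cite{RW25} determines the correlation that Glauber dynamics attains on $\mu_{\beta M}$ for $\beta<1$, assuming that the Sherrington--Kirkpatrick (SK) model mixes rapidly at $\beta$. This range never contains the posterior, which has $\beta=\lambda>1$. At such temperatures the configurations uncorrelated with $x$ form a spin glass, and the mixing assumption is not expected to hold.

\paragraph{Unknown signal strength.}
A statistician rarely knows $\lambda$, and the Bayesian response is to give it a prior. Fix any probability measure $\varpi$ whose support is $[1,\infty)$, the range in which estimation is possible. With $e(\sigma)=\frac1N\sigma^\top M\sigma$, the joint posterior of the spike and the signal strength is
\begin{equation}\label{eq:pi}
\pi(\sigma,db)\propto\exp\Big(N\Big(\frac{b\,e(\sigma)}2-\frac{b^2}4\Big)\Big)\varpi(db).
\end{equation}
We write $\pi$ also for the marginal law of $\sigma$. We study ordinary Glauber dynamics for this marginal: choose a uniformly random coordinate and resample it from $\pi$ given the others. The chain is time-homogeneous and reversible, and it does not depend on $\lambda$ except through $M$.

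\subsection{Main results}

For $g\sim\cN(0,1)$ let $\psi(\gamma)=\E\tanh^2(\gamma+\sqrt\gamma g)$, and let $q_*$ be the positive solution of $q=\psi(\lambda^2q)$. This is the state evolution fixed point of Bayes AMP and the correlation of a posterior sample with the spike. The minimum mean-squared error for $xx^\top$ is $(1-q_*^2+o(1))N^2$ \cite{DAM17}. Our main theorem answers Question~\ref{q:main} affirmatively for $\pi$.

\begin{theorem}\label{thm:main}
Fix $\lambda>1$ and let $T/N^2\to\infty$. Let $(\sigma_t)$ be Glauber dynamics for $\pi$, and let $\E_{\sigma_0}$ denote expectation over the chain started at $\sigma_0$. Then, in probability over $(x,W)$,
\begin{align}
\max_{\sigma_0\in\{\pm1\}^N}\ \frac1T\sum_{t<T}\E_{\sigma_0}\Big[\,\Big|\tfrac1N|x^\top\sigma_t|-q_*\Big|+|e(\sigma_t)-\lambda|\,\Big]&\longrightarrow0,\label{eq:main1}\\
\max_{\sigma_0\in\{\pm1\}^N}\ \frac1{N^2}\,\E_{\sigma_0}\Big\|\frac1T\sum_{t<T}\sigma_t\sigma_t^\top-\E[xx^\top\mid M]\Big\|_F^2&\longrightarrow0.\label{eq:main2}
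\end{align}
Here $\E[xx^\top\mid M]$ is the Bayes estimator that knows $\lambda$.
\end{theorem}

The initialization may depend adversarially on $x$ and $W$, and no mixing assumption is made. Telling the chain the true signal strength destroys this guarantee.

\begin{proposition}\label{prop:trap}
There is $c>0$ such that for every sufficiently large $\lambda$, with probability $1-o(1)$, there is an initialization from which Glauber dynamics for $\mu_{\lambda M}$ satisfies $\frac1N|x^\top\sigma_t|\le1/\lambda$ for all $t\le e^{cN}$, except with probability $e^{-cN}$.
\end{proposition}

Theorem~\ref{thm:main} therefore concerns the posterior $\pi$ specifically. We do not settle the behavior of $\mu_{\lambda M}$ from a \emph{random} start, and we do not prove mixing in total variation.

The proof rests on a link between Glauber dynamics and AMP that holds at every temperature, including the glassy ones.

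\begin{theorem}[Informal, see Proposition~\ref{prop:amp} and Corollary~\ref{cor:tap}]
Fix $\beta>0$ and run Glauber dynamics for $\mu_{\beta M}$ for $\omega(N)$ steps from any start. At a typical time, AMP initialized at the current configuration converges to an approximate solution of the Thouless--Anderson--Palmer (TAP) equations. This solution satisfies Plefka's stability condition and has the same correlation with $x$ as the configuration.
\end{theorem}

\subsection{Related work}

\paragraph{Algorithms for the spiked Wigner model.}
Spectrally initialized AMP is Bayes-optimal for all $\lambda>1$ \cite{MV21}. Li \cite{Li26} samples $\mu_{\lambda M}$ in total variation for all known $\lambda>1$, using TAP-based proposals and a Metropolis correction. Results for local chains have been more restricted. Weak recovery at high temperature is proved in \cite{LMRRW24}, which introduced locally stationary distributions, and is sharpened in \cite{RW25}. For $\mu_{\lambda M}$ itself, Glauber dynamics mixes rapidly given strong side information \cite{BER26}, and mixes within a phase from starts with correlation at least $C/\lambda$ \cite{PS26}. Langevin dynamics for a spherical spike is studied in \cite{GGY26}.

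\paragraph{Mixing in the SK model.}
In zero field, all $\beta<1$ are now covered by simulated annealing \cite{DHMR26} and by a spectral gap \cite{Ope26}. We use neither result. To our understanding, the idea of deriving TAP equations from single-site identities, through an Onsager-corrected recursion started at the spin configuration and controlled uniformly over diagonal matrices, is present in \cite{Ope26} for $\beta<1$, and we do not claim it. Section~\ref{sec:amp} gives a self-contained treatment at every temperature. It uses the Stein operator for two-Gaussian mixtures due to Chatterjee \cite{Cha10}. Proposition~\ref{prop:trap} adapts the slow-mixing argument of Sellke \cite{Sel25}.

\paragraph{Counting TAP solutions.}
The expected number of solutions of the TAP equations \cite{TAP77} was computed by Bray and Moore \cite{BM80}. Fan, Mei and Montanari \cite{FMM21} used a rigorous Kac--Rice bound to control low-energy solutions in our model at large $\lambda$. Approximate critical points of spherical models are treated in \cite{HS23}. The new point here is an inequality showing that one scalar constraint makes the Bray--Moore exponent negative at every stable spurious solution, for every $\lambda$.

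\paragraph{Learning the temperature.}
It is well known in physics that learning parameters amounts to imposing Nishimori identities, and that the Nishimori line avoids the equilibrium glass phase \cite{DKMZ11,ZK16}. That picture concerns equilibrium states. Our theorem concerns every state in which the chain could get stuck.

\subsection{Organization}
Section~\ref{sec:overview} outlines the proof, Section~\ref{sec:open} lists open problems, and Section~\ref{sec:prelim} collects tools. Section~\ref{sec:dyn} proves the main results from three propositions, which are established in Sections~\ref{sec:amp}, \ref{sec:count} and~\ref{sec:ineq}.

\section{Technical Overview}\label{sec:overview}

After $\omega(N^2)$ steps, the time-averaged law $\nu$ of the chain is locally stationary for $\pi$. Given $\sigma$, the signal strength in \eqref{eq:pi} concentrates at $b=\max(e(\sigma),1)$. So a state in which the chain lingers must be an equilibrium state \emph{at the inverse temperature prescribed by its own energy}. We classify such states.

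\paragraph{From local stationarity to TAP.}
Run AMP with $\sigma\sim\nu$ as its zeroth iterate. The $j$th iterate depends on $\sigma$ only through non-backtracking paths of length $j$. Local stationarity then forces the iterates to behave like a backward martingale, each local field being a noisier observation of $\sigma$ than the last. Backward martingales converge, so we obtain an approximate solution $y\in\R^N$ of
\[ y=bM\tanh y-b^2(1-q)\tanh y,\qquad q=\tfrac1N|\tanh y|^2 . \]
The condition $e(\sigma)=b$ turns into the scalar identity $\frac1N\sum_iy_i\tanh y_i=b^2q$.

\paragraph{The identity excludes glassy solutions.}
The expected number of solutions whose entries have empirical law $P$ is at most about $e^{N\Sigma(b,P)}$, for an explicit functional $\Sigma$. In general $\Sigma$ can be positive. We prove that under the scalar identity and Plefka's condition it is negative, except at the Bayes fixed point. The only other possibility is $y=0$ with $b=1$.

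\paragraph{Leaving the uninformative solution.}
The solution $y=0$ must be excluded at the scale of fluctuations. We condition on the Gaussian variable $z$ of the restricted Gaussian dynamics used in \cite{RW25}. This reveals $x^\top\sigma$ up to variance $N/\lambda$ and leaves an SK model in a tiny field. We show that the conditional law has essentially maximal entropy, so $x$ is a generic direction for it. A linear response argument then gives $\Var(x^\top\sigma\mid b,z)\ge(1-o(1))N$. This is a contradiction because $\lambda>1$.

\section{Conjectures and open questions}\label{sec:open}

\begin{question}
Is Glauber dynamics for $\mu_{\lambda M}$ Bayes-optimal from a uniformly random start, for every $\lambda>1$?
\end{question}
By Proposition~\ref{prop:trap}, local stationarity alone cannot answer this.

\begin{question}
Does Glauber dynamics for $\pi$ mix in $O(N\log N)$ steps, modulo the global sign? Does Theorem~\ref{thm:main} extend to priors supported on $[0,\infty)$?
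\end{question}
For such priors the free energy is flat in $b$ on $[0,1/\lambda]$, and the chain would have to diffuse across this interval. It would also be interesting to know for which priors on the spike an analogue of Proposition~\ref{prop:ineq} holds.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $\ip{u,v}=\frac1Nu^\top v$, $\|u\|^2=\ip{u,u}$ and $\tau(A)=\frac1N\tr A$. The Euclidean norm is $|u|$. Scalar functions act entrywise, and $\varphi_s$ is the $\cN(0,s)$ density. For a real variable $y$ we abbreviate $\sT=\tanh y$ and $\sS=\sech^2y$.

We place the instances for all $N$ on one probability space and fix a realization in an event of probability one. On this event $\|W\|_\op\le3$ for large $N$ and $\max_i|W_{ii}|\to0$. It also includes the almost sure statements in Lemma~\ref{lem:free}, Proposition~\ref{prop:count} and the proof of Lemma~\ref{lem:var}. Unless stated otherwise, $\E$ and $\Pr$ then refer only to spins and auxiliary variables. All statements about sequences also hold along subsequences.

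\subsection{Locally stationary distributions}
We measure local stationarity by
\[ \cD(\nu\|\mu)=\sum_{k=1}^N\E_\nu\KL\big(\nu(\sigma_k\mid\sigma_{-k})\,\|\,\mu(\sigma_k\mid\sigma_{-k})\big). \]

\begin{lemma}\label{lem:ls}
\begin{enumerate}[label=(\roman*)]
\item If $\nu_t$ is the law at time $t$ of Glauber dynamics for $\mu$, then $\cD(\frac1T\sum_{t<T}\nu_t\|\mu)\le N\log(1/\mu_{\min})/T$.
\item Let $\omega$ be drawn from a kernel given $\sigma$, and let $\nu_\omega,\mu_\omega$ be the conditional laws of $\sigma$ under the priors $\nu,\mu$. Then $\E_\nu\cD(\nu_\omega\|\mu_\omega)\le\cD(\nu\|\mu)$.
\item If $\mu$ is a product measure, then $|\E_\nu\sigma-\E_\mu\sigma|^2\le2\KL(\nu\|\mu)\le2\cD(\nu\|\mu)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Resampling coordinate $k$ lowers $\KL(\nu\|\mu)$ by the $k$th summand of $\cD$. Both $\KL$ and $\cD$ are convex in $\nu$, so (i) follows by telescoping. For (ii), apply the chain rule to $(\sigma_k,\omega)$ given $\sigma_{-k}$ in both orders. Part (iii) is Pinsker's inequality and the tensorization of entropy.
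\end{proof}

\subsection{The scalar channel}
The function $\psi$ is increasing and strictly concave, with $\psi(0)=0$, $\psi'(0)=1$ and $\psi(\infty)=1$ \cite{DAM17}. For a discrete random vector $\sigma$ and a Brownian motion $B$, the I-MMSE identity \cite{GSV05} gives
\begin{equation}\label{eq:immse}
H(\sigma)=\frac12\int_0^\infty\E\big|\sigma-\E[\sigma\mid t\sigma+B_t]\big|^2dt .
\end{equation}
In particular $\frac12\int_0^\infty(1-\psi)=\log2$.

Let $\sK_s(y',\cdot)$ be the law of $y'+s\epsilon+\sqrt s\,g$, where $\epsilon\in\{\pm1\}$ has mean $\tanh y'$. Its density is $e^{-s/2}\varphi_s(y-y')\cosh y/\cosh y'$. These kernels commute with $y\mapsto-y$ and form a semigroup with generator $\frac12\partial_y^2+\sT\partial_y$. The generator sends $\sT$, $y\sT$, $\sT^2$ to $0$, $1$, $\sS^2$ respectively. The measure $\delta_0\sK_s$ is the symmetrization of $\cN(s,s)$. The map $P\mapsto P\sK_s$ is injective, because Gaussian convolution is.

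\subsection{Words in the noise matrix}
Let $A\in\{W,M\}$. A \emph{word} is a product $D_0AD_1\cdots AD_r$ with diagonal $D_l$, and a \emph{polynomial} is a sum of words. We use the Fock space model of a semicircular element \cite{Voi91}. The space is $\bigoplus_{n\ge0}(\R^N)^{\otimes(n+1)}$, with the inner product $\ip{\cdot,\cdot}$ on each factor, and we call $n$ the \emph{degree}. Diagonal matrices act on the first factor. Put $\Omega=\mathbf 1\in\R^N$ and $\sa u=\mathbf 1\otimes u$. Then $\sa$ raises the degree by one, $\sa^*$ lowers it by one and kills degree $0$, and
\begin{equation}\label{eq:contract}
\sa^*D\sa=\tau(D).
\end{equation}
The \emph{symbol} $\widehat\sP$ of a polynomial $\sP$ is obtained by substituting $\sa+\sa^*$ for $A$ and applying the result to $\Omega$. For a word, $\ip{\Omega,\widehat\sP}$ is a sum over non-crossing pairings of the letters $A$ placed on a circle. A pairing cuts the disc into regions, and each region contributes $\tau$ of the product of its diagonal matrices.

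\begin{lemma}\label{lem:free}
Almost surely, for every $r$, we have $\tau(\sP)-\ip{\Omega,\widehat\sP}\to0$ uniformly over words of length at most $r$ with $\|D_l\|_\op\le1$.
\end{lemma}
\begin{proof}
Take $A=W$; a bounded rank-one change affects $\tau(\sP)$ by $O(1/N)$. For fixed $D_l$, Wick's formula gives $\E_W\tau(\sP)=\ip{\Omega,\widehat\sP}+O(1/N)$. On $\{\|W\|_\op\le3\}$, $\tau(\sP)$ is an $O(1/N)$-Lipschitz function of the underlying standard Gaussians. So within this event a deviation by $\varepsilon$ has probability $e^{-\Omega(N^2)}$. Take a union bound over a sup-norm net of the $D_l$, which has size $e^{O(N)}$.
\end{proof}

\section{The dynamics of Glauber on the posterior}\label{sec:dyn}

We first state the three propositions on which the proof rests.

\begin{definition}\label{def:adm}
Let $A\in\{W,M\}$. A sequence of random pairs $(\sigma,\omega)$, with functions $b=b(\omega)$ and $v=v(\omega)\in\R^N$, is \emph{admissible} if $1/C\le b\le C$ and $\|v\|\le C$ with probability $1-o(1)$, and
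\begin{equation}\label{eq:adm}
\frac1N\sum_k\E\big|\E[\sigma_k\mid\sigma_{-k},\omega]-\tanh(bA\sigma+v)_k\big|\longrightarrow0 .
\end{equation}
\end{definition}
By Pinsker's inequality, \eqref{eq:adm} holds if $\E\,\cD(\nu_\omega\|\mu_{bA,v})=o(N)$, where $\nu_\omega$ is the law of $\sigma$ given $\omega$. Starting from $m^{-1}=0$ and $m^0=\sigma$, define
\begin{equation}\label{eq:amp}
y^{j+1}=bAm^j+v-b^2(1-q_j)m^{j-1},\qquad m^{j+1}=\tanh y^{j+1},\qquad q_j=\|m^j\|^2,
\end{equation}
and put $s_j=b^2(q_{j-1}-q_j)$.

The norms $\|y^j\|$ are bounded uniformly in $j$. Hence $b$ and the empirical law of $(x_i,\sigma_i,y^1_i,y^2_i,\dots)$ converge jointly in distribution along subsequences, and averages of continuous functions of linear growth converge too. We call the result a \emph{limit}. By Skorokhod's theorem we may treat the convergence as almost sure. We write $\mathbf E$ for integration against the limiting empirical law, and keep the same names for limiting scalars.

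\begin{proposition}\label{prop:amp}
For an admissible sequence and fixed $j\ge1$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item Let $w=w(\omega)$ satisfy $\|w\|\le C$ with probability $1-o(1)$. Then $\ip{\sigma-m^j,w}$, $\ip{\sigma-m^j,m^j}$ and $\|m^{j-1}-m^j\|^2-(q_{j-1}-q_j)$ tend to $0$ in probability.
\item In every limit, almost surely, $\mathbf E[\sigma\mid y^1]=\tanh y^1$, and the law of $y^j$ given $(x,y^{j+1})$ is $\sK_{s_j}(y^{j+1},\cdot)$.
\end{enumerate}
\end{proposition}

For a law $P$ on $\R$ with finite mean, set $m=\E_P\sT$ and $q=\E_P\sT^2$. Call $y\in\R^N$ a \emph{$\delta$-solution of type $(b,P)$} if the empirical law of $(x_iy_i)$ is within $W_1$-distance $\delta$ of $P$ and
\[ \|y-bM\tanh y+b^2(1-q)\tanh y\|\le\delta . \]
When $q>0$, put $h=b\lambda m$ and $\gamma=b^2q$, and define the Bray--Moore exponent
\[ \Sigma(b,P)=-\KL\big(P\,\|\,\cN(h,\gamma)\big)+\frac{\big(\E_P[(y-h)\sT-\gamma\sS]\big)^2}{4\gamma q}. \]

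\begin{proposition}\label{prop:count}
Almost surely the following holds for every $(b,P)$ with $b>0$, $q>0$, $b^2\E_P\sS^2\le1$ and $\Sigma(b,P)<0$. There is $\delta>0$ such that for all large $N$ there is no $\delta$-solution of type $(b,P)$.
\end{proposition}

\begin{proposition}\label{prop:ineq}
Let $P$ be a law with finite mean and $q>0$, and let $\gamma=\E_P[y\sT]$. Suppose that $\gamma\E_P\sS^2\le q$, and let $h\in\R$ satisfy $hm\ge0$. Then
\[ \KL\big(P\,\|\,\cN(h,\gamma)\big)\ge\frac{(\gamma q-hm)^2}{4\gamma q}, \]
with equality only if $P=\cN(h,\gamma)$ and $|h|=\gamma$.
\end{proposition}

\subsection{Only two fixed points survive}

\begin{corollary}\label{cor:tap}
Consider an admissible sequence with $A=M$ and $v=0$. In every limit, almost surely, the law of $xy^j$ converges in $W_1$ as $j\to\infty$ to a law $P$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The law of $xy^j$ is $P\sK_{b^2(q_{j-1}-q)}$.
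\item $\ip{x,\sigma}\to m$, and $e=\lim e(\sigma)$ satisfies $\E_P[y\sT]-b^2q=b(e-b)$.
\item Plefka's condition \cite{Ple82} holds: $b^2\E_P\sS^2\le1$.
\item For each $\delta>0$, a $\delta$-solution of type $(b,P)$ exists for all large $N$ in the subsequence.
\end{enumerate}
\end{corollary}
\begin{proof}
The $s_j$ are nonnegative and summable, and $\sK_s$ moves a law by at most $s+\sqrt s$ in $W_1$. This gives the convergence and (i).

Proposition~\ref{prop:amp}(i) with $w=x$ gives $\ip{x,\sigma}\to m$. Also, $be=\mathbf E[\sigma y^1]=\mathbf E[y^1\tanh y^1]=\E_P[y\sT]+b^2(1-q)$, which proves (ii).

We have $s_1=b^2(1-q_1)>0$. Since the generator sends $\sT^2$ to $\sS^2$, every $s_j$ is positive and $s_{j+1}=s_j\big(b^2\mathbf E\sech^4y^{j+1}+O(s_j)\big)$. Summability forces (iii).

Finally, $y^{j+1}$ satisfies the TAP equation up to $O(\|m^{j-1}-m^j\|+\|m^j-m^{j+1}\|+|q_j-q|)$, which is small for large $j$.
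\end{proof}

Let $\bar q_0=1$ and $\bar q_j=\psi(\lambda^2\bar q_{j-1})$, so that $\bar q_j\downarrow q_*$.

\begin{lemma}\label{lem:two}
Suppose $\cD(\nu\|\pi)=o(N)$. Draw $\sigma\sim\nu$ and $b\sim\pi(\cdot\mid\sigma)$, and run \eqref{eq:amp} with $A=M$ and $v=0$. In every limit, almost surely, one of the following holds.
\begin{itemize}
\item \emph{Informative case:} $b=e=\lambda$, $|m|=q_*$, and $q_j=\bar q_j$ for all $j$.
\item \emph{Uninformative case:} $b=e=1$, $m=0$, and $\sigma y^1$ has law $\cN(1,1)$.
\end{itemize}
\end{lemma}
\begin{proof}
Given $\sigma$, the law of $b$ is proportional to $e^{-N(b-e(\sigma))^2/4}\varpi(db)$. The energies are bounded and $\varpi$ has support $[1,\infty)$, so $b=\max(e,1)$ in the limit. Since $\pi(\cdot\mid b)=\mu_{bM}$, Lemma~\ref{lem:ls}(ii) shows that $(\sigma,b)$ is admissible.

If $e<1$, then $b=1$ and Corollary~\ref{cor:tap}(ii) gives $\E_P[y\sT]<q$. This is impossible because $y\sT\ge\sT^2$. Hence $e=b$ and $\E_P[y\sT]=b^2q$.

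If $q=0$, then $P=\delta_0$, and Plefka's condition gives $b=1$. Thus $y^1\sim\delta_0\sK_1$. Together with $\mathbf E[\sigma\mid y^1]=\tanh y^1$, this gives $\sigma y^1\sim\cN(1,1)$.

If $q>0$, then $\E_P[(y-h)\sT-\gamma\sS]=\gamma q-hm$. Corollary~\ref{cor:tap}(iii)--(iv) and Proposition~\ref{prop:count} give $\Sigma(b,P)\ge0$. By Proposition~\ref{prop:ineq}, $P=\cN(\pm\gamma,\gamma)$ and $|h|=\gamma$. For this law $|m|=q=\psi(\gamma)$. So $b\lambda q=b^2q$, that is, $b=\lambda$, and then $q=q_*$. By Corollary~\ref{cor:tap}(i), the symmetrized law of $y^j$ is $\delta_0\sK_{\lambda^2q_{j-1}}$, so $q_j=\bar q_j$.
\end{proof}

\subsection{The uninformative fixed point is unstable}

\begin{lemma}\label{lem:var}
Let $b\to1$ and $z\to0$ be deterministic, and suppose $\cD(\nu\|\mu_{bW,zx})\to0$. Suppose that under $\nu$ the empirical law of $(\sigma_i(W\sigma)_i)$ tends to $\cN(1,1)$ in probability. Then $\Var_\nu(x^\top\sigma)\ge(1-o(1))N$.
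\end{lemma}
\begin{proof}
We may assume that the variance is at most $N$.

\emph{Step 1: $\KL(\nu\|\mu_W)=o(N)$.}
Fix $t\ge0$, and let $\omega=t\sigma+B_t$ and $v=zx+\omega$. By Lemma~\ref{lem:ls}(ii) this is admissible with $A=W$. In any limit $\sigma y^1\sim\cN(1+t,1+t)$, so the symmetrized law of $y^1$ is $\delta_0\sK_{t+q_{j-1}}\sK_{1-q_{j-1}}$. By Proposition~\ref{prop:amp}(ii), it is also the image under $\sK_{1-q_{j-1}}$ of the symmetrized law of $y^j$. Injectivity identifies the latter as $\delta_0\sK_{t+q_{j-1}}$. Hence
\begin{equation}\label{eq:se}
q_j=\psi(t+q_{j-1}),\qquad q_0=1 .
\end{equation}
So $q_j$ decreases to the unique solution $q(t)$ of $q=\psi(t+q)$, and $q(0)=0$.

With $w=\E[\sigma\mid\omega]$, Proposition~\ref{prop:amp}(i) gives
\[ \E\|\sigma-w\|^2=\E\|\sigma-m^j\|^2+\E\|m^j-w\|^2+o(1)\ge1-\E q_j-o(1). \]
Apply \eqref{eq:immse} and Fatou's lemma, and substitute $t=\gamma-\psi(\gamma)$:
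\[ \liminf\frac{H(\nu)}N\ge\frac12\int_0^\infty(1-q(t))\,dt=\frac12\int_0^\infty(1-\psi)(1-\psi')\,d\gamma=\log2-\frac14 . \]
The partition function of $\mu_W$ has mean $2^Ne^{N/4}$, so almost surely it is at most $2^Ne^{N/4+o(N)}$. Since $\E_\nu\ip{\sigma,W\sigma}\to1$, the claim follows.

\emph{Step 2: an auxiliary diffusion.}
Fix an integer $c\ge4$ and let $K=b(W+cI)\succ0$. Put $u=K^{1/2}\sigma+g$ with $g\sim\cN(0,I)$. Under the prior $\mu_{bW,zx}$, the law of $\sigma$ given $u$ is a product measure with mean
\[ f(u)=\tanh(K^{1/2}u+zx). \]
Under $\nu$, the log-density of $u$ has gradient $-u+K^{1/2}f(u)+\xi$, where $\xi=K^{1/2}(\E_\nu[\sigma\mid u]-f(u))$. By Lemma~\ref{lem:ls}(ii)--(iii), $\E|\xi|^2\to0$.

Let $\mathcal L$ be the generator of $du_t=(-u_t+K^{1/2}f(u_t))\,dt+\sqrt2\,dB_t$, and set $f_t=e^{t\mathcal L}f$. Its Jacobian is $\nabla f_t(u)=\E[R_t\mid u_0=u]$, where
\begin{equation}\label{eq:response}
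R_t=\Delta_tK^{1/2}Y_t,\qquad\dot Y_t=(K^{1/2}\Delta_tK^{1/2}-I)Y_t,\qquad Y_0=I,
\end{equation}
and $\Delta_t=\diag\sech^2(K^{1/2}u_t+zx)$. In particular $\|R_t\|_\op\le Ce^{Ct}$.

Integration by parts gives $\E[F\,\mathcal LG]=-\E[\nabla F^\top\nabla G]-\E[F\,\xi^\top\nabla G]$ for scalar $F,G$. Consequently, uniformly on bounded time intervals,
\begin{gather}
\frac d{dt}\E|f_t|^2=-2\E\|\nabla f_t\|_F^2+o(N),\qquad\E|f_t|^2=\E[f^\top f_{2t}]+o(N),\label{eq:fdt}\\
\frac d{dt}\Var(x^\top f_t)=-2\E|\nabla f_t^\top x|^2+o\Big(\sqrt{N\Var(x^\top f_t)}\Big).\notag
\end{gather}
The second identity in \eqref{eq:fdt} comes from differentiating $\E[f_r^\top f_{2t-r}]$ in $r$. Moreover, $x^\top f$ is within $o(\sqrt N)$ of $\E[x^\top\sigma\mid u]$ in $L^2$. So $\Var(x^\top f_t)=O(N)$, and for fixed $L$,
\begin{equation}\label{eq:varlb}
\Var(x^\top\sigma)\ge2\int_0^L\E|\nabla f_t^\top x|^2dt-o(N).
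\end{equation}

\emph{Step 3: $x$ is a generic direction.}
Run two conditionally independent paths from $u$, and let $Q=2\int_0^LR_t(R'_t)^\top dt$. The integral term in \eqref{eq:varlb} equals $\E[x^\top Qx]$. By \eqref{eq:fdt},
\[ \E\tr Q=\E|f|^2-\E|f_L|^2+o(N). \]
Let $Q^0$ be the same function of the two paths, with $(b,z)$ replaced by $(1,0)$ in \eqref{eq:response}. Since $\sech^2(\sqrt b\,y\pm z)\to\sech^2y$ uniformly in $y$, we have $\|Q-Q^0\|_\op=o(1)$.

Let $\mathbb Q$ be the law of $\sigma$ and the two paths when $\sigma\sim\mu_W$ and $(b,z)=(1,0)$. Neither $\mathbb Q$ nor $Q^0$ depends on $x$, and $\|Q^0\|_\op=O(1)$. Apply the Hanson--Wright inequality in $x$, followed by Markov's inequality and Borel--Cantelli. Almost surely, for all integers $c,L$ and all $\varepsilon>0$,
\[ \mathbb Q\big(|x^\top Q^0x-\tr Q^0|>\varepsilon N\big)\le e^{-\Omega(N)} . \]
The actual law has relative entropy $o(N)$ with respect to $\mathbb Q$. Indeed, the spins contribute $o(N)$ by Step 1. The means of $u$ given $\sigma$, and the drifts, differ uniformly by $o(\sqrt N)$, so they contribute $o(N)$ by Girsanov's theorem. Hence the displayed event has probability $o(1)$ under the actual law, and
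\begin{equation}\label{eq:varlb2}
\Var(x^\top\sigma)\ge\E|f|^2-\E|f_L|^2-o(N).
\end{equation}

\emph{Step 4: $\lim_{L\to\infty}\limsup_N\E\|f_L\|^2=0$.}
Suppose not. By \eqref{eq:fdt} and a diagonal argument, there are $\varepsilon>0$, a subsequence, and slowly growing $L_N\to\infty$ with two properties: \eqref{eq:fdt} holds up to time $2L_N$, and $\E\|f_t\|^2\ge\varepsilon$ for all $t\le L_N$. Choose $t\le L_N$ with $\E\|\nabla f_{2t}\|_F^2=o(N)$, and set $F(\sigma)=\E[f_{2t}(u)\mid\sigma]$. Then
\[ \E\ip{\sigma,F}=\E\ip{f,f_{2t}}+o(1)\ge\varepsilon-o(1). \]

Write $\sigma^{\oplus k}$ for $\sigma$ with coordinate $k$ flipped. This flip shifts the mean of $u$ by $\pm2K^{1/2}e_k$, a vector of bounded length. Integrate along the shift and apply Cauchy--Schwarz to the Gaussian likelihood ratio. This gives
\[ |F(\sigma)-F(\sigma^{\oplus k})|^2\le C\,\E\big[|\nabla f_{2t}K^{1/2}e_k|^2\mid\sigma\big]. \]
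Thus $\sum_k\E|F(\sigma)-F(\sigma^{\oplus k})|^2=o(N)$.

Now let $\omega=F(\sigma)+g'$ with fresh Gaussian noise $g'$. Revealing $\omega$ changes $\E[\sigma_k\mid\sigma_{-k}]$ by at most $C\,\E|F(\sigma)-F(\sigma^{\oplus k})|$ in $L^1$. So $(\sigma,\omega)$ is admissible with $A=W$ and $v=zx$. Proposition~\ref{prop:amp}(i) with $w=\omega$ gives
\[ \E\ip{\sigma,F}=\E\ip{\sigma,\omega}=\E\ip{m^j,\omega}+o(1)\le2\sqrt{\E q_j}+o(1). \]
The iterates $m^j$ are those of Step 1 with $t=0$. By \eqref{eq:se} the right side is small for large $j$, a contradiction.

Finally, $K^{1/2}u=bc\,\sigma+bW\sigma+K^{1/2}g$, and the last two terms have normalized norm $O(\sqrt c)$. So $\liminf_N\E\|f\|^2\to1$ as $c\to\infty$. Letting $L\to\infty$ and then $c\to\infty$ in \eqref{eq:varlb2} finishes the proof.
\end{proof}

\begin{theorem}\label{thm:ls}
If $\cD(\nu\|\pi)\to0$, then every limit in Lemma~\ref{lem:two} is almost surely informative.
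\end{theorem}
\begin{proof}
Suppose the uninformative case has positive probability along a subsequence. Given $(\sigma,b)$, draw an independent $g\sim\cN(0,1)$ and set
\[ z=b\lambda\ip{x,\sigma}+\sqrt{b\lambda/N}\,g . \]
Completing the square shows that $\pi(\cdot\mid b,z)=\mu_{bW,zx}$. Since $b\ge1$,
\begin{equation}\label{eq:varub}
\Var(x^\top\sigma\mid b,z)\le\frac N\lambda\,\E[g^2\mid b,z].
\end{equation}

Let $E=\{|z|\le q_*/2\}$. By Lemma~\ref{lem:two}, $E$ agrees up to probability $o(1)$ with $\{|\ip{x,\sigma}|\le q_*/2\}$, which is independent of $g$. Also $\Pr(E)$ is bounded below. So $\E[g^2\mid E]\to1$. By Markov's inequality, given $E$, we have $\E[g^2\mid b,z]\le\sqrt\lambda$ with probability bounded away from zero.

Given $E$, with probability $1-o(1)$ the pair $(b,z)$ and the conditional law $\nu_{b,z}$ also satisfy the hypotheses of Lemma~\ref{lem:var}. This follows from Lemmas~\ref{lem:two} and~\ref{lem:ls}(ii) and Markov's inequality. Choose a deterministic sequence $(b,z)$ with all these properties. Then \eqref{eq:varub} bounds the variance by $N/\sqrt\lambda$, contradicting Lemma~\ref{lem:var}.
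\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Choose $T_0$ with $N^2\ll T_0\ll T$. Let $\mathcal M$ be the finite set of time-averaged laws of the chain, over all starts and all horizons in $[T_0,T]$. This set depends only on $M$. Since $\log(1/\pi_{\min})=O(N)$, Lemma~\ref{lem:ls}(i) gives $\cD(\nu\|\pi)\to0$ uniformly on $\mathcal M$. Theorem~\ref{thm:ls} applies to every sequence $\nu\in\mathcal M$, so its conclusion is uniform on $\mathcal M$. This proves \eqref{eq:main1}.

Let $X=\frac1N\E[xx^\top\mid M]$ and $X_j=\frac1Nm^j(m^j)^\top$. By Theorem~\ref{thm:ls} and Proposition~\ref{prop:amp}(i), uniformly on $\mathcal M$,
\[ \E_\nu\big\|X_j-\tfrac1Nxx^\top\big\|_F^2\to1-2q_*^2+\bar q_j^{\,2}. \]
Choose $\nu\in\mathcal M$, as a function of $M$, to maximize $\E_\nu\|X_j-X\|_F^2$. Then $X_j$ is a randomized estimator based on $M$. By \cite{DAM17}, $\E_{x,W}\|X-\frac1Nxx^\top\|_F^2\to1-q_*^2$. Pythagoras' theorem therefore gives
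\[ \E_{x,W}\max_{\nu\in\mathcal M}\E_\nu\|X_j-X\|_F^2\le\bar q_j^{\,2}-q_*^2+o(1). \]
Combine this with Proposition~\ref{prop:amp}(i) and let $j\to\infty$. In probability, uniformly over $\nu\in\mathcal M$ and $\|w\|\le1$,
\begin{equation}\label{eq:moments}
\E_\nu\ip{\sigma,w}^2=\ip{w,Xw}+o(1),\qquad\E_\nu\ip{\sigma,X\sigma}=q_*^2+o(1),\qquad\|X\|_F^2=q_*^2+o(1).
\end{equation}

For independent uniform times $s,t<T$, the expectation in \eqref{eq:main2}, divided by $N^2$, equals
\[ \E\ip{\sigma_s,\sigma_t}^2-2\E\ip{\sigma_t,X\sigma_t}+\|X\|_F^2 . \]
In the first term, condition on the earlier time $r=\min(s,t)$ and restart the chain from $\sigma_r$. By \eqref{eq:moments} with $w=\sigma_r$, this term is $\E\ip{\sigma_r,X\sigma_r}+o(1)$. The law of $\sigma_r$ is within $o(1)$ in total variation of a mixture of members of $\mathcal M$. So the first term is $q_*^2+o(1)$, and \eqref{eq:main2} follows. \qed

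\subsection{Proof of Proposition~\ref{prop:trap}}

By \cite[Theorem 3]{DGZ23} (see also \cite{Sel25}), there is $\kappa\in(0,1)$ with the following property. For every $\delta>0$, with probability $1-o(1)$, some $\sigma_0$ satisfies $\sigma_{0,i}(W\sigma_0)_i\ge\kappa$ for all but $\delta N$ indices $i$. Choose $\sigma_0$ as a function of $W$, so that $\ip{x,\sigma_0}=o(1)$ in probability.

Let $\rho=\kappa/(8\lambda)$, and let $\sigma$ differ from $\sigma_0$ in $\lfloor\rho N\rfloor$ places. By a union bound, all principal submatrices of $W$ of this size have norm $O(\sqrt{\rho\log(1/\rho)})$. Hence
\[ \frac{e(\sigma)-e(\sigma_0)}2\le-2\kappa\rho+C\sqrt\delta+C\rho^{3/2}\sqrt{\log(1/\rho)}+2\lambda\rho^2+o(1)\le-\kappa\rho , \]
provided $\lambda$ is large and $\delta$ is then taken small. By reversibility, the chain is at $\sigma$ at any given time with probability at most $\mu_{\lambda M}(\sigma)/\mu_{\lambda M}(\sigma_0)\le e^{-\kappa^2N/8}$. For large $\lambda$ there are at most $e^{\kappa^2N/16}$ such $\sigma$. A union bound over time keeps the chain inside this Hamming sphere, where $|\ip{x,\sigma_t}|\le2\rho+o(1)\le1/\lambda$. \qed

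\section{Message passing from a locally stationary configuration}\label{sec:amp}

This section proves Proposition~\ref{prop:amp}. We restrict to those $\omega$ for which the bounds on $b$, $v$ and $w$ hold. For a map $F(\sigma,\omega)\in\R^N$, let $\partial F$ be the matrix with columns $\partial_kF=\frac12\sigma_k(F(\sigma)-F(\sigma^{\oplus k}))$.

\begin{definition}
A \emph{field} is a sequence of maps $F$ such that, uniformly in $(\sigma,\omega)$,
\[ \|F\|\le C,\qquad\partial F=\sP+E,\qquad\|E\|_F^2=o(N). \]
Here $\sP$ is a sum of at most $C$ words of length at most $C$, whose diagonal matrices are bounded by $C$ and may depend on $(\sigma,\omega)$. We regard $\sP$ as part of the data and write $\widehat F=\widehat\sP$. The field has \emph{order $j$} if $\widehat F$ has no component of degree less than $j$.
\end{definition}

Fields form a vector space, and $AF$ is a field with symbol $(\sa+\sa^*)\widehat F$. The field $\sigma$ has symbol $\Omega$. A function of $\omega$ with bounded norm has symbol $0$, so it has every order.

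\begin{lemma}\label{lem:calc}
\begin{enumerate}[label=(\roman*)]
\item If $F,G,H$ are fields, then $\ip{G,H}F$ is a field with symbol $\ip{G,H}\widehat F$.
\item Let $F^1,\dots,F^r$ have order $1$, and let $\phi:\R^r\to\R$ be bounded with bounded first and second derivatives. Then $\phi(F^1,\dots,F^r)$ is a field with symbol $\sum_l\diag(\partial_l\phi)\widehat{F^l}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every field has $\|\partial G\|_\op=o(\sqrt N)$ and $\|\partial G\|_F=O(\sqrt N)$. For $S=\ip{G,H}$,
\[ |\partial_kS|\le|\ip{\partial_kG,H}|+|\ip{G,\partial_kH}|+2\|\partial_kG\|\,\|\partial_kH\| , \]
so $\sum_k|\partial_kS|^2=o(1)$. The $k$th column of $\partial(SF)-S\,\partial F$ is $(\partial_kS)F(\sigma^{\oplus k})$. This proves (i).

In (ii), the Taylor remainder in entry $(i,k)$ is at most $C\sum_l\min\big(|(\partial F^l)_{ik}|,|(\partial F^l)_{ik}|^2\big)$. It therefore suffices to show that $\sum_{i,k}\sP_{ik}^4=o(N)$ whenever $\widehat\sP$ has no component of degree $0$. For independent diagonal matrices $U,V$ of random signs,
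\[ \frac1N\sum_{i,k}\sP_{ik}^4=\E_{U,V}\,\tau\big(U\sP V\sP^\top U\sP V\sP^\top\big). \]
Expand the right side by Lemma~\ref{lem:free}. A region containing exactly one $U$, or exactly one $V$, contributes $O(N^{-1/2})$ in $L^2$. So only pairings in which the two $U$'s share a region and the two $V$'s share a region survive. Because the letters interlace, all four then lie in one region, and each copy of $\sP$ is paired internally. These pairings sum to $\tau(D^4)$, where $D$ is the degree-$0$ component of $\widehat\sP$ viewed as a diagonal matrix. By assumption $D=0$.
\end{proof}

Let $\Delta_j=\diag\sech^2y^j$ for $j\ge1$, so that $\tau(\Delta_j)=1-q_j$. By Lemma~\ref{lem:calc}, \eqref{eq:contract} and induction, $y^j$ and $m^j$ are fields with
\begin{equation}\label{eq:symbols}
\widehat{y^j}=b\,\sa\,\widehat{m^{j-1}},\qquad\widehat{m^j}=\Delta_j\widehat{y^j}.
\end{equation}
Indeed, the term $b\,\sa^*\widehat{m^j}=b^2(1-q_j)\widehat{m^{j-1}}$ is exactly cancelled by the Onsager term in \eqref{eq:amp}. Thus $y^j$ and $m^j$ have order $j$.

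Put $d^j=m^{j-1}-m^j$, and write $\simeq$ for equality up to an error that tends to $0$ in probability.

\begin{lemma}\label{lem:mart}
For every $j\ge1$ and every field $F$ of order $j$, we have $\ip{d^j,F}\simeq0$.
\end{lemma}
\begin{proof}
\emph{Base case.}
Smoothly truncating the entries of $F$ at height $L$ preserves its order and changes $\ip{d^1,F}$ by $O(1/L)$. So assume that $F$ has bounded entries. Let $G=\ip{d^1,F}F$, a field of order $1$.

Let $D$ hold the signs of the diagonal of $\partial G$. By Lemma~\ref{lem:free},
\[ \frac1N\sum_k|(\partial G)_{kk}|=\tau(D\,\partial G)=\ip{D\Omega,\widehat G}+o(1)=o(1). \]
So we may replace each $G_k$ by its value at $\sigma_k=1$, which is a bounded function of $(\sigma_{-k},\omega)$. Now \eqref{eq:adm} gives $\E\ip{d^1,F}^2=\E\ip{d^1,G}\to0$.

\emph{Inductive step.}
Assume the claim up to $j$. Taking $F=m^j$ gives
\begin{equation}\label{eq:incr}
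\ip{d^j,m^{j-1}}\simeq\|d^j\|^2\simeq q_{j-1}-q_j .
\end{equation}
Let $F$ have order $j+1$ and let $\phi\in C_c^\infty(\R^3)$. Put $\Phi=\phi(y^j,y^{j+1},F)$ and $D=\diag(\partial_1\phi)$. The symbol of $\Phi$ is $D\widehat{y^j}$ plus terms of degree at least $j+1$. By \eqref{eq:contract} and \eqref{eq:symbols}, the field $bA\Phi-b^2\tau(D)m^{j-1}$ has order $j$. The inductive hypothesis and \eqref{eq:incr} then give
\[ \ip{bAd^j,\Phi}=\ip{d^j,bA\Phi}\simeq s_j\tau(D). \]
Subtracting consecutive steps of \eqref{eq:amp},
\[ y^j-y^{j+1}-s_jm^j=bAd^j+s_jd^j-b^2(1-q_{j-1})d^{j-1}, \]
where the last term is absent for $j=1$. Since $\Phi$ has order $j$, its inner products with $d^j$ and $d^{j-1}$ are negligible. Hence
\[ \ip{y^j-y^{j+1}-s_jm^j,\Phi}\simeq s_j\tau(D). \]

Pass to a subsequential limit of $s_j$ and of the empirical law of $(y^j,y^{j+1},F)$. Denote the limits by $s\ge0$ and $(y,y',f)$. Almost surely, for all $\phi$,
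\[ \mathbf E[(y-y'-s\tanh y)\,\phi]=s\,\mathbf E[\partial_y\phi]. \]
If $s=0$, this says $y=y'$. If $s>0$, the conditional law $p$ of $y$ given $(y',f)$ solves $sp'=-(y-y'-s\tanh y)p$ in the sense of distributions. In both cases $p=\sK_s(y',\cdot)$. This kernel preserves the mean of $\tanh$, so $\mathbf E[(\tanh y-\tanh y')f]=0$. That is, $\ip{d^{j+1},F}\simeq0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:amp}]
Part (i) follows from \eqref{eq:incr} and Lemma~\ref{lem:mart}, since $\sigma-m^j=\sum_{l\le j}d^l$. For part (ii), apply Lemma~\ref{lem:mart} with $j=1$ to smooth functions of $y^1$, and take $F=x$ in the inductive step.
\end{proof}

\section{Counting approximate TAP solutions}\label{sec:count}

We prove Proposition~\ref{prop:count} by comparing two estimates for the volume of the set of approximate solutions. The first requires a determinant bound.

\begin{lemma}\label{lem:det}
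Fix $b,\varepsilon>0$. There is $\eta>0$ such that the following holds for all large $N$. Let $0\preceq\Delta\preceq I$ be diagonal with $b^2\tau(\Delta^2)\le1+\eta$. Put $\chi=\tau(\Delta)$ and $J=I+b^2\chi\Delta-bM\Delta$. Then
\[ \tfrac12\tau\log(J^\top J+\eta)\le\tfrac12b^2\chi^2+\varepsilon . \]
\end{lemma}
\begin{proof}
Let $J_t=I+t^2b^2\chi\Delta-tbM\Delta$ and $L(t)=\frac12\tau\log(J_t^\top J_t+\eta)$. Then $L'(t)=\tau(S\dot J_t)$, where $S=(J_t^\top J_t+\eta)^{-1}J_t^\top$ has operator norm at most $\eta^{-1/2}$. Write $\|B\|_2^2=\tau(B^\top B)$.

By \eqref{eq:contract}, $J_t$ acts on the Fock space as $(1-tb\,\sa^*\Delta)(1-tb\,\sa\Delta)$. Let $G$ be a polynomial with symbol $\sum_{l\le n}(tb\,\sa\Delta)^l\Omega$. It is given by the same three-term recursion as \eqref{eq:symbols}. For $t\le1-\eta$, the $l$th summand has squared norm $(t^2b^2\tau(\Delta^2))^l\le t^l$. Take $n$ large in terms of $\eta$. Then Lemma~\ref{lem:free} gives
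\[ J_tG=I+E,\qquad\|E\|_2\le\eta,\qquad\|G\|_2^2\le\frac2{1-t},\qquad\tau(\dot J_tG)=2tb^2\chi^2-tb^2\chi^2+o(1). \]
Now $S=G-\eta(J_t^\top J_t+\eta)^{-1}G-SE$, and
\[ \|\eta(J_t^\top J_t+\eta)^{-1}\|_2=\|\eta(J_tJ_t^\top+\eta)^{-1}(J_tG-E)\|_2\le\sqrt\eta\,\|G\|_2+\eta . \]
Hence $L'(t)=tb^2\chi^2+O(\sqrt\eta/(1-t))$ on $[0,1-\eta]$. On $[1-\eta,1]$ we use $L'=O(\eta^{-1/2})$. Integrating gives $L(1)\le\frac12b^2\chi^2+O(\sqrt\eta\log(1/\eta))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
It is enough to treat one pair $(b,P)$. Indeed, a $\delta/C$-solution of a nearby type is a $\delta$-solution of type $(b,P)$, and countably many such neighborhoods cover the set of pairs in the statement.

By sign symmetry take $x=\mathbf 1$. Let $\chi=1-q$ and $\Phi(y)=y-bM\tanh y+b^2\chi\tanh y$. Fix a small $\varepsilon>0$, take $\eta$ from Lemma~\ref{lem:det}, and then choose $\delta\ll\delta_1\ll\varepsilon\eta$. Define
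\[ \mathcal A=\big\{y:\ \|\Phi(y)\|\le(1+2\varepsilon)\delta_1,\ \ \|y\|\le C,\ \ W_1(\text{empirical law of }y,\,P)\le3\delta_1/\sqrt\eta\big\}. \]

\emph{Lower bound on the volume.}
Suppose $y_0$ is a $\delta$-solution. The TAP equation bounds $\|y_0\|$. Let $J$ be as in Lemma~\ref{lem:det} for $\Delta=\diag\sech^2y_0$, so that $\|\nabla\Phi(y_0)-J\|_\op=O(\delta)$. Put $B=(J^\top J+\eta)^{-1/2}$. The set of $g\in\R^N$ with
\[ \big|\|g\|-1\big|\le\varepsilon\qquad\text{and}\qquad\frac1N\sum_i(Bg)_i^4\le\frac{12}{\eta^2} \]
has Gaussian measure at least $\frac12$. Its Lebesgue measure is therefore at least $(2\pi e)^{N/2}e^{-C\varepsilon N}$. For such $g$, Taylor expansion and $\|JB\|_\op\le1$ show that $y_0+\delta_1Bg\in\mathcal A$. By Lemma~\ref{lem:det},
\begin{equation}\label{eq:vol}
\mathrm{vol}(\mathcal A)\ge(2\pi e\delta_1^2)^{N/2}\exp\big(-N(b^2\chi^2/2+C\varepsilon)\big).
\end{equation}

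\emph{Upper bound on the expected volume.}
Fix $y$ satisfying the last two conditions in the definition of $\mathcal A$, and write $\sT=\tanh y$. The vector $bW\sT$ is Gaussian with covariance $b^2(\|\sT\|^2I+\sT\sT^\top/N)$. Up to a factor $e^{\varepsilon N}$, its density at a point $w$ of bounded norm is
\[ (2\pi\gamma)^{-N/2}\exp\Big(-\frac N{2\gamma}\Big(\|w\|^2-\frac{\ip{w,\sT}^2}{2q}\Big)\Big). \]
The condition on $\Phi(y)$ confines $bW\sT$ to a ball of volume at most $(2\pi e\delta_1^2)^{N/2}e^{2\varepsilon N}$. Its center is $w=y-h\mathbf 1+b^2\chi\sT$, up to an error that vanishes with $\delta_1$.

Let $\mathcal S=\E_P[(y-h)\sT-\gamma\sS]$. Then $\ip{y-h\mathbf 1,\sT}$ is close to $\gamma\chi+\mathcal S$. Expanding the square, the exponent divided by $N$ is within $\varepsilon$ of
\[ -\frac{\|y-h\mathbf 1\|^2}{2\gamma}-\frac{b^2\chi^2}2+\frac{\mathcal S^2}{4\gamma q}. \]
Integrate over $y$, using Sanov's theorem for $\cN(h,\gamma)$ and the lower semicontinuity of relative entropy. This gives
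\[ \E_W\,\mathrm{vol}(\mathcal A)\le(2\pi e\delta_1^2)^{N/2}\exp\big(N(\Sigma(b,P)-b^2\chi^2/2+C\varepsilon)\big). \]
If $\Sigma=-\infty$, read any negative number in its place. By Markov's inequality, \eqref{eq:vol} has probability at most $e^{N(\Sigma+C\varepsilon)}$. This is summable for small $\varepsilon$.
\end{proof}

\section{Understanding the Bray--Moore exponent}\label{sec:ineq}

It remains to prove Proposition~\ref{prop:ineq}. For parameters $\alpha,\theta,\gamma$ we write
\[ h=\alpha\gamma,\qquad s=\theta\gamma,\qquad z=y-s\sT,\qquad a(\theta)=(1-2\theta)(1-\theta). \]
We reduce the proposition to a bound on the one-dimensional integral
\begin{equation}\label{eq:Z}
\cZ=\E_{y\sim\cN(h,\gamma)}\exp\big(\theta(y-h)\sT-s+(1-\theta)s\sT^2\big)=\int\varphi_\gamma(z-h)\,e^{-s\sS-\theta s\sT^2/2}\,dy .
\end{equation}

\begin{lemma}\label{lem:Z}
If $\gamma>0$, $0<\theta\le\frac12$ and $\alpha\ge\sqrt{a(\theta)}$, then $\cZ<1$.
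\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:ineq}]
By reflection assume $h,m\ge0$, and assume that the relative entropy is finite. Put $\alpha=h/\gamma$ and $\theta=\frac12(1-\alpha m/q)\le\frac12$. The claim is that $\KL(P\|\cN(h,\gamma))\ge\theta^2\gamma q$.

\emph{Case $\theta=0$.}
The inequality is trivial, and equality means $P=\cN(h,\gamma)$. For that law, $q=\alpha m=\E[\sT\,\alpha\tanh(\alpha y)]$. The integrand is strictly increasing in $\alpha$ and equals $\sT^2$ at $\alpha=1$. So $\alpha=1$.

\emph{Case $\theta<0$.}
Here $(1-s\sS)\varphi_\gamma(z-h)$ is a probability density in $y$. Use it as a test density, together with $\log(1+u)>u-u^2/2$ for $u>0$. Since $\E[(y-h)\sT-\gamma\sS]=2\theta\gamma q$,
\[ \KL(P\|\cN(h,\gamma))>2\theta^2\gamma q-\tfrac12\theta^2\gamma\,(q+\gamma\E\sS^2)\ge\theta^2\gamma q . \]

\emph{Case $\theta>0$.}
Let $D$ be the relative entropy of the symmetrization of $P$ with respect to $\cN(0,\gamma)$. The chain rule, and the variational formula for the sign of $y$ given $|y|$, give
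\[ \KL(P\|\cN(0,\gamma))\ge D+\E[\alpha z-\log\cosh(\alpha z)] . \]
Also $\theta^2\gamma q=(1-\theta)sq-\alpha sm$. Therefore
\[ \theta^2\gamma q-\KL(P\|\cN(h,\gamma))\le G(\alpha,\theta)-D,\qquad G(\alpha,\theta)=\E\log\cosh(\alpha z)-\frac{\alpha^2\gamma}2+(1-\theta)sq . \]

Now maximize $G$ over $[0,\infty)\times[0,\frac12]$, with $P$ and $\gamma$ fixed. The Donsker--Varadhan inequality gives $G(\cdot,0)\le D$. So if every maximizer has $\theta=0$, our point is not a maximizer and we have strict inequality.

Otherwise, let $(\alpha,\theta)$ now denote a maximizer with $\theta>0$. Add $\theta\,\E[y\sT-\gamma]=0$ to $G$ and apply Donsker--Varadhan again. This gives $G-D\le\log\cZ$. By Lemma~\ref{lem:Z}, it remains to check that $\alpha^2\ge a(\theta)$.

This is clear if $\theta=\frac12$ or $\alpha\ge1$. In the remaining case $\alpha>0$, since $G(0,\cdot)$ is increasing. With $\tilde m=\E[\sT\tanh(\alpha z)]$, the stationarity equations are
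\begin{equation}\label{eq:stat}
\alpha\tilde m=(1-2\theta)q,\qquad\alpha\gamma=\E[y\tanh(\alpha z)]-s\tilde m .
\end{equation}

We claim that $\tanh(\alpha z)/\sT$ increases on $y>0$. Where $z<0$, it equals $-\tanh(w\sT)/\sT$ with $w=\alpha(s-y/\sT)$ positive and decreasing, so it increases. Where $z>0$, convexity of $z$ gives $z'\ge z/y$. Since $\alpha z\le y$, the logarithmic derivative of $\tanh(\alpha z)$ satisfies
\[ \frac{2\alpha z'}{\sinh(2\alpha z)}\ge\frac2{\sinh(2y)} , \]
and the right side is the logarithmic derivative of $\sT$. This proves the claim.

The function $y/\sT$ also increases. Chebyshev's association inequality under the measure $\sT^2dP/q$ therefore gives $\E[y\tanh(\alpha z)]\ge\gamma\tilde m/q$. By \eqref{eq:stat}, $\alpha^2\ge(1-2\theta)(1-\theta q)\ge a(\theta)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:Z} for $\gamma\le2$}

Vary $\gamma$ with $\theta$ and $h/\sqrt\gamma$ fixed. As $\gamma\downarrow0$, $\alpha$ increases and $\cZ\to1$. So it suffices to show that $d\cZ/d\gamma<0$ under the hypotheses of the lemma.

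Put
\[ \kappa=1-2\theta,\qquad U=\sT+y\sS,\qquad V=\sT-y\sS,\qquad r=\alpha\tanh(\alpha z). \]
Let $\Psi$ be the exponent in the first form of \eqref{eq:Z}. Along the flow, $dy/d\gamma=y/(2\gamma)$, and so
\[ \frac{d\Psi}{d\gamma}=\frac\theta{2\gamma}(y-h)U-\theta+\theta(1-\theta)\sT U . \]
Gaussian integration by parts and $U'=2-2\sT U$ give
\[ \frac{d\cZ}{d\gamma}=\frac\theta2\E\big[e^\Psi U(\Psi'-2\theta\sT)\big]=-\frac{\theta^2}2\E\Big[e^\Psi U\big(V-\gamma\sS((1+\kappa)\sT-\alpha)\big)\Big]. \]

Symmetrize in $y$. This replaces $\alpha$ by $r$ in the integrand. It replaces the weight by a positive multiple of the even weight $e^{\Lambda(y)}\varphi_\gamma(y)$, where $\Lambda=\theta y\sT+(1-\theta)s\sT^2+\log\cosh(\alpha z)$. We have
\[ \Lambda'=\theta U+(1+\kappa)s\sT\sS+r(1-s\sS). \]
Write $\widetilde\E$ for expectation under the even weight. We must show that
\[ \widetilde\E[UV]>\gamma\,\widetilde\E\big[U\sS((1+\kappa)\sT-r)\big]. \]

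Take $g=V(\sT+\kappa y\sS)/y$. Then $yg\le UV$, and $\widetilde\E[yg]=\gamma\widetilde\E[g'+\Lambda'g]$. So it suffices to prove, for $y>0$, that
\begin{equation}\label{eq:point}
g'+\Lambda'g>U\sS\big((1+\kappa)\sT-r\big).
\end{equation}
Let $\ell=y\sS/\sT=2y/\sinh(2y)\in(0,1)$. Using $V'=2y\sT\sS$ and $(\sT/y)'=-V/y^2$, and multiplying by $y/(V\sT^2)$, inequality \eqref{eq:point} becomes
\begin{equation}\label{eq:point2}
(1-3\kappa)\ell+\frac{1+\ell}{1-\ell}\,\ell\,\frac r\sT+(1+\kappa\ell)\frac{\Lambda'}\sT>k(y),\qquad k(y)=\frac V{y\sT^2}.
\end{equation}

Write $a=a(\theta)=\kappa(1+\kappa)/2$. Since $\gamma\le2$, we have $s\le1-\kappa$, and so $z\ge0$ and $r\ge a\tanh z$. The subtraction formula for $\tanh$ gives $\tanh z\ge\sT(1-s)/(1-s\sT^2)$. Hence $r/\sT\ge r_0:=a(1-s)/(1-s\sT^2)$, where
\[ a\ge r_0\ge\max\Big(a\kappa,\ a-\frac{1+\kappa}2s\sS\Big). \]
Since $\frac{1+\kappa}2+a\le1+\kappa$, it follows that
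\[ \frac{\Lambda'}\sT\ge\theta(1+\ell)+a=\frac{1+\kappa^2}2+\frac{1-\kappa}2\ell . \]
So the left side of \eqref{eq:point2} is at least
\[ F(\ell)=\frac{1+\kappa^2}2+\frac\ell2\big(3-6\kappa+\kappa^2+2\kappa^3\big). \]
Using $2\kappa^3\ge2\kappa^2-\kappa/2$, we find
\[ F(0)\ge\frac12,\qquad F\Big(\frac14\Big)\ge\frac{7-6.5\kappa+7\kappa^2}8>\frac23,\qquad F(1)\ge\frac{4-6.5\kappa+4\kappa^2}2>\frac23 . \]
As $F$ is affine, $F\ge\frac12$ on $[0,1]$ and $F>\frac23$ on $[\frac14,1]$.

On the other side, with $u=2y$,
\[ k=\frac{2(\sinh u-u)}{u(\cosh u-1)} . \]
This is a ratio of power series whose coefficient ratios $2/(2n+1)$, $n\ge1$, decrease. So $k$ decreases from $\frac23$. At $y=1.63$ we have $\ell=0.2506\ldots>\frac14$ and $k=0.4964\ldots<\frac12$. Since $\ell$ also decreases, \eqref{eq:point2} holds on both sides of this point.

\subsection{Proof of Lemma~\ref{lem:Z} for $\gamma\ge2$}

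Since $\int\varphi_\gamma(z-h)(1-s\sS)\,dy=1$, the second form of \eqref{eq:Z} gives
\[ e^{\theta s/2}\cZ-1=\int\varphi_\gamma(z-h)\big[e^{-s(1-\theta/2)\sS}-1+s\sS\big]dy . \]
The bracket is even, and it is at most $\frac{\theta s}2[\sS+\gamma(1-\theta/2)^2\sS^2]$. Also $e^{\theta s/2}-1\ge\frac{\theta s}2e^{\theta s/4}$. It is thus enough to show that $\mathcal R<1$, where
\[ \mathcal R=\frac{e^{-\theta^2\gamma/4}}{\sqrt{2\pi\gamma}}\int K(z)\big[\sS+\gamma(1-\theta/2)^2\sS^2\big]dy,\qquad K(z)=\frac{e^{-(z-h)^2/2\gamma}+e^{-(z+h)^2/2\gamma}}2 . \]

If $h^2\le\gamma$, then $K\le e^{-h^2/2\gamma}$, because $\cosh u\le e^{u^2/2}$. Moreover $\max K$ is nonincreasing in $h$, because it is attained at some $|z|\le h$, where $\partial_hK\le0$. So $K\le e^{-\min(1,a\gamma)/2}$. Using $\int\sS=2$ and $\int\sS^2=\frac43$, and setting $c=\frac23(1-\theta/2)^2$, we obtain
\begin{equation}\label{eq:R}
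\mathcal R\le\sqrt{2/\pi}\;e^{-\min(1,a\gamma)/2-\theta^2\gamma/4}\big(\gamma^{-1/2}+c\gamma^{1/2}\big).
\end{equation}

\emph{Case $a\gamma\le1$.}
The logarithmic derivative in $\gamma$ of the last factor is at most $\frac c2(3-2\sqrt2)<0.058$, while $\frac a2+\frac{\theta^2}4\ge\frac1{16}$. So the bound is largest at $\gamma=2$. With $w=\frac12-\theta$, its value there is
\[ \pi^{-1/2}e^{-1/8-w/2-5w^2/2}\Big(\frac74+w+\frac{w^2}3\Big)\le2\pi^{-1/2}e^{-1/8}<0.996 . \]

\emph{Case $a\gamma\ge1$ and $\gamma\le6$.}
Here \eqref{eq:R} is at most $\sqrt{2/(\pi e)}\,\big(6^{-1/2}+\frac23\sqrt6\big)<0.99$.

\emph{Case $a\gamma\ge1$, $\gamma\ge6$ and $\theta\ge0.27$.}
Now $c<\frac12$ and $\gamma^{1/2}e^{-\theta^2\gamma/4}\le\sqrt{2/e}/\theta<3.18$. So \eqref{eq:R} is at most $0.484\,(0.41+1.59)<0.97$.

\emph{Case $\gamma\ge6$ and $\theta\le0.27$.}
Now $\alpha^2\ge\frac13$. Hence $s\le h/2$, $h^2\ge2\gamma$ and $h\ge\gamma/\sqrt3$. For $|y|\le h/2$ we have $|z|\le\max(|y|,s)\le h/2$.

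The derivative $K'$ has the sign of $h\tanh(hz/\gamma)-z$. This function is concave on $z\ge0$, vanishes at $0$, and is positive at $h/2$. So $K$ increases on $[0,h/2]$, and for $|y|\le h/2$,
\[ K(z)\le\tfrac12(1+e^{-2})e^{-h^2/8\gamma}\le0.568\,e^{-\gamma/24}. \]
This region contributes at most
\[ \sqrt{2/\pi}\cdot0.568\cdot\tfrac56\,\gamma^{1/2}e^{-\gamma/24}<0.80 , \]
because $\gamma^{1/2}e^{-\gamma/24}\le\sqrt{12/e}$. On $|y|>h/2$ we have $K\le1$ and $\sS\le4e^{-h}$, and the integral of $\sS$ over this set is at most $4e^{-h}$. So it contributes at most
\[ \frac{4e^{-h}(1+4\gamma e^{-h})}{\sqrt{2\pi\gamma}}<0.04 . \]
Hence $\mathcal R<1$ in every case. This completes the proof of Lemma~\ref{lem:Z}, and with it that of Theorem~\ref{thm:main}. \qed

\end{document}
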